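\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage{microtype}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\eps}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\step}[2]{\noindent\emph{Step #1. #2.}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dir}{dir}
\DeclareMathOperator{\wid}{wid}

\begin{document}

\title{On the approximation ratio of farthest insertion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Farthest insertion builds a traveling salesman tour by repeatedly taking the point farthest from those already visited and inserting it where it costs least. We show that on metric spaces with at most $n$ points it can exceed the optimum by a factor of order $\log n/\log\log n$, and that in Euclidean space of any dimension it is always within a universal constant factor of the optimum. This answers, in both settings, a question going back to Rosenkrantz, Stearns and Lewis (1977).
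\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\parindent 0pt
\setlength{\parskip}{0.20cm plus1mm minus1mm}

\section{Introduction}
\label{sec:intro}

\subsection{Overview}

Let $(X,d)$ be a metric space with $n \ge 2$ points. A \emph{tour} $T$ of a subset of $X$ is a cyclic ordering of that subset. Its \emph{edges} are the pairs of consecutive points, and its length $|T|$ is the sum of the lengths of its edges. (A tour of one point has one edge, of length zero, and a tour of two points has two edges.) We write $\OPT(X)$ for the least length of a tour of $X$.

An \emph{insertion method} goes through the points of $X$ in some order $p_1,\dots,p_n$, beginning with the tour of $\{p_1\}$. When it reaches a point $p$, it replaces an edge $xy$ of the current tour by $xp$ and $py$, choosing the edge so as to minimize the \emph{cost}
\[\Delta(p;x,y)=d(x,p)+d(p,y)-d(x,y).\]
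\emph{Farthest insertion} is the method in which each $p_k$, $k \ge 2$, maximizes the distance to $\{p_1,\dots,p_{k-1}\}$. A \emph{run} is any execution of it, with any first point and any way of breaking ties.

Rosenkrantz, Stearns and Lewis \cite{rsl} proved that every insertion method returns a tour of length at most $(\lceil \log_2 n\rceil+1)\OPT(X)$. For particular orders, the following is known about the \emph{approximation ratio}, that is, the worst value of $|T|/\OPT(X)$.
\begin{itemize}
\item If the next point is always the nearest one, or the one which is cheapest to insert, then the ratio is at most $2$ \cite{rsl}.
\item If the order is chosen by an adversary, then the ratio is $\Omega(\log n/\log\log n)$, even in the Euclidean plane. This is due to Azar \cite{azar} and to Bafna, Kalyanasundaram and Pruhs \cite{bkp}.
\item If the order is uniformly random, then the ratio is $\Omega(\log\log n/\log\log\log n)$, again in the plane \cite{azar}.
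\item For farthest insertion, Hurkens \cite{hurkens} obtained the lower bounds $6.5$ for general metrics and $2.43$ for Euclidean instances.
\end{itemize}

In experiments, farthest insertion does better than the two rules which come with a guarantee of $2$ \cite{rsl,bentley}. Is its ratio also bounded by a constant? This was left open in \cite{rsl}. The bounds of Hurkens and the general $O(\log n)$ bound are the best that we know of, both for general metrics and for the plane. We show that the answer depends on the geometry: it is no for general metrics, and yes for Euclidean space.

Our approach has a parallel in the work of Miller, Ransford and Yip \cite{mry} on the $\ell^2$ distortion of random triangulations. Inside such a triangulation they find a \emph{thin Laakso structure}. This consists of a geodesic segment, a second route of almost the same length beside it, and the same configuration again on each of the resulting segments (see \cite{laakso,bgn} for the deterministic originals). One level of the structure has a tiny effect, which is measured by the parallelogram law, and their theorem comes from accumulating this effect over many scales. Both parts of this scheme have analogues here, although we need no theorem from \cite{mry}. Our lower bound forces the tour to follow many thin Laakso structures at once. Our upper bound uses the parallelogram law, summed over scales, to show that in Hilbert space the tour always has a cheaper option. Recursive constructions of diamond type have long been used against online algorithms \cite{iw,aa} and against insertion in an adversarial order \cite{azar,bkp}. The extra difficulty here is that the metric itself dictates the order.

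\subsection{Main results}

The first theorem shows that the logarithmic bound of \cite{rsl} is sharp for farthest insertion, up to a factor of $\log\log n$.

\begin{theorem}
\label{thm:metric}
There is a constant $c>0$ such that, for every sufficiently large $n$, there is a metric space $X$ with at most $n$ points on which every run of farthest insertion returns a tour $T$ with
\[|T| \ge c\,\frac{\log n}{\log\log n}\,\OPT(X).\]
\end{theorem}

\begin{theorem}
\label{thm:euclid}
There is a universal constant $C$ such that, for every finite set $X \subseteq \ell^2$, every run of farthest insertion returns a tour $T$ with
\[|T| \le C\cdot \OPT(X).\]
\end{theorem}

Theorem~\ref{thm:euclid} applies in particular to the plane, and its constant does not depend on the dimension. The constant given by the proof is very large. We do not determine its best value, nor whether the factor $\log\log n$ in Theorem~\ref{thm:metric} can be removed.

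\subsection{Outline}

We first record some facts about the algorithm, and then describe the two proofs.

\subsubsection{Radii and phases}
\label{sec:phases}
Fix a run. For $k \ge 2$, let $R(p_k)$ be the distance from $p_k$ to $\{p_1,\dots,p_{k-1}\}$ and let $c(p_k)$ be the cost paid to insert $p_k$. The radii $R(p_k)$ are non-increasing in $k$. Since $p$ could be inserted next to its nearest vertex, the final tour $T$ satisfies
\begin{equation}
\label{eq:basic}
|T|=\sum_{p \ne p_1} c(p), \qquad 0 \le c(p) \le 2R(p).
\end{equation}
For $j \in \Z$, let $X_j$ consist of $p_1$ and the points with $R(p)>2^{-j}$. This is an initial segment of the order. Its points are more than $2^{-j}$ apart, and every point of $X$ is within $2^{-j}$ of it. We call $X_j \setminus X_{j-1}$ \emph{phase $j$}. If this phase is non-empty, then $|X_j|\,2^{-j} \le \OPT(X)$. Therefore
\begin{equation}
\label{eq:one_phase}
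\sum_{p \in X_j \setminus X_{j-1}} c(p) \le 4\,\OPT(X).
\end{equation}
Finally, an insertion does not change the cyclic order of the earlier points. Each intermediate tour is thus the restriction of $T$ to the points selected so far.

\subsubsection{Interlaced thin Laakso structures}
To prove Theorem~\ref{thm:metric}, we arrange for $K$ strands of the tour to run along a circle, with interlaced vertices. The farthest rule refines the circle dyadically. We choose the metric so that each new point is inserted in the edge of which it is the midpoint. That edge is replaced by a route which is longer by a factor of $1+\Theta(1/K)$, and the same then happens to each half. Every strand therefore follows its own thin Laakso structure and grows exponentially. The optimal tour pays for this growth only once.

Placing the strands on the circle is expensive, and the optimal tour has to bear that expense as well. It is a fixed expense, however, and after about $K\log K$ levels it is no larger than the length of one strand.

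\subsubsection{The Euclidean case}
In this construction, it must be expensive to insert a point in a long edge even if the point is close to one of the endpoints. In $\ell^2$, the cost of such an insertion is at most the distance to that endpoint times the square of an angle. We use this as follows.

Fix a large constant $\Lambda$, and consider a point $p$ of radius about $r$ and a ball of radius about $\Lambda r$ around it. By the traveling salesman theorem of Jones, Okikiolu and Schul \cite{jones,okikiolu,schul}, the set $X$ is close to a line in this ball, with errors which sum to $O_\Lambda(\OPT(X))$. If some edge inside the ball passes over $p$, then these errors pay for $p$. Otherwise we call $p$ \emph{exposed}. The main observation is that one passage of the tour through the ball can be adjacent to only $O(1)$ exposed points of a given phase, although the ball has room for about $\Lambda$ of them. We can therefore charge the exposed points to the bending of $T$ and to its long edges, with a small coefficient. The outcome is
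\[|T| \le C_\Lambda\,\OPT(X)+C\Lambda^{-1/3}|T|,\]
and the last term can be absorbed when $\Lambda$ is large.

\subsubsection{Organization}
Section~\ref{sec:circle} defines the metric on the circle and compares insertion costs in it. Section~\ref{sec:instance} adds the points which put the strands in place and proves Theorem~\ref{thm:metric}. Section~\ref{sec:curves} collects estimates for curves in $\ell^2$. Section~\ref{sec:exposed} defines exposed points and bounds their costs, and Section~\ref{sec:ratio} adds up these bounds to prove Theorem~\ref{thm:euclid}.

\section{Estimates for the chords of a circle}
\label{sec:circle}

Fix an odd integer $K \ge 3$, and set
\[\eps=\frac{1}{4K}, \qquad \lambda=2-\eps.\]
Our metric charges $\lambda^i$ for a jump of size at most $2^i$. For $t \ge 0$, let
\[\phi(t)=\inf\Big\{\sum_k \lambda^{i_k} : \sum_k 2^{i_k} \ge t\Big\},\]
where the infimum is over finite, possibly empty, families of integers $i_k \in \Z$.

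\begin{lemma}[Properties of $\phi$]
\label{lem:phi}
The function $\phi$ is non-decreasing and subadditive, and the following hold.
\begin{enumerate}[(i)]
\item\label{it:scaling} $\phi(2t)=\lambda\phi(t)$ for all $t \ge 0$, and $\phi(2^i)=\lambda^i$ for all $i \in \Z$.
\item\label{it:size} $\phi(t) \ge t$ for $0 \le t \le 1$, and $\phi(1/K) \le 4/K$.
\item\label{it:recursion} $\phi(t) \ge \min\big(1,\ \lambda^{-1}+\phi(t-\tfrac12)\big)$ for $\tfrac12<t \le 1$.
\end{enumerate}
\end{lemma}

\begin{proof}
\step{1}{Scaling and size} Monotonicity, subadditivity and the identity $\phi(2t)=\lambda\phi(t)$ follow from the definition. Let $\kappa=\log_2\lambda$, so that $1-\eps \le \kappa<1$. Since $t \mapsto t^\kappa$ is increasing and subadditive, $\phi(t) \ge t^\kappa$. Using a single jump gives $\phi(2^i) \le \lambda^i$ and $\phi(t) \le 2t^\kappa$. This proves~\eqref{it:scaling}. It also proves~\eqref{it:size}, because $K^{1-\kappa} \le K^{1/(4K)} \le 2$.

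\step{2}{The recursion} Take a family with $\sum_k 2^{i_k} \ge t>\frac12$. Replacing two equal exponents $i,i$ by $i+1$ preserves this sum and lowers $\sum_k\lambda^{i_k}$, so we may assume that the exponents are distinct. The largest of them is then at least $-1$. If it is at least $0$, then $\sum_k \lambda^{i_k} \ge 1$. If it equals $-1$, then the other jumps add up to at least $t-\frac12$, and so $\sum_k\lambda^{i_k} \ge \lambda^{-1}+\phi(t-\frac12)$.
\end{proof}

Cutting a unit jump in half raises its price by $2/\lambda-1$, which is about $\eps/2$. The next lemma says that a cut at any other multiple of $1/(2K)$ raises it by more than $\eps$.

\begin{lemma}[Cost of an uneven cut]
\label{lem:uneven}
Let $S=\{k/(2K) : k \in \Z,\ 0<k<2K,\ k \ne K\}$. Then
\[\phi(t)+\phi(1-t)>1+\eps \quad\text{for all}\quad t \in S.\]
\end{lemma}

\begin{proof}
Let $\Phi$ be the minimum of the left-hand side over $S$. By symmetry it is attained at some $t<\frac12$. We apply part~\eqref{it:recursion} of Lemma~\ref{lem:phi} to $1-t$. If $\phi(1-t) \ge 1$, then
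\[\Phi \ge 1+t \ge 1+2\eps.\]
Otherwise,
\[\Phi \ge \frac1\lambda+\phi(t)+\phi(\tfrac12-t)=\frac{1+\phi(2t)+\phi(1-2t)}{\lambda} \ge \frac{1+\Phi}{\lambda}.\]
Here we used that $2t \in S$, which holds because $K$ is odd. In this case $\Phi \ge 1/(\lambda-1)=1/(1-\eps)>1+\eps$.
\end{proof}

Let $M$ be the power of two with $8K \le M<16K$, and set
\[J=\lceil 8K\log K\rceil, \qquad N=M2^J.\]
The \emph{circle} is $\Z_N=\Z/N\Z$, and $\|x-y\| \in [0,N/2]$ is the usual cyclic distance on it. Define
\[\rho(x,y)=\phi\!\left(\frac{\|x-y\|}{K}\right)+\frac{\|x-y\|}{N}.\]
This is a metric by Lemma~\ref{lem:phi}. The second term is there to make $\rho$ a \emph{strictly} increasing function of $\|x-y\|$. Let $U$ be the diameter of $(\Z_N,\rho)$. Since $N/(2K) \le 2^{J+3}$, we have $U \le \lambda^{J+3}+\frac12 \le 9\lambda^J$. By the choice of $J$,
\begin{equation}
\label{eq:diameter}
MU \le 9N(1-\eps/2)^J \le \frac{9N}{K}.
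\end{equation}

\begin{definition}[Chords]
For $0 \le j \le J$, a \emph{chord of level $j$} is a pair $\{x,x+K2^j\}$ with $x \in 2^j\Z_N$. If $j \ge 1$, its \emph{midpoint} is $x+K2^{j-1}$, which divides it into two chords of level $j-1$, called its \emph{halves}. A \emph{trivial pair} is a pair $\{x,x\}$ with $x \in 2^J\Z_N$.
\end{definition}

The endpoints of a chord are at cyclic distance at most $N/8$, and there are $N/2^j$ chords of level $j$. Since $K$ is odd, for $j<J$ each odd multiple of $2^j$ is the midpoint of exactly one chord of level $j+1$. Likewise, each chord of level $j$ is a half of exactly one chord of level $j+1$. We write $\Delta_\rho$ for the insertion cost in the metric $\rho$.

\begin{proposition}[The cheapest chord]
\label{prop:chord}
Let $0 \le j<J$. Let $\{x,y\}$ be a chord of level $j$ or $j+1$, or a trivial pair, and let $p \in 2^j\Z_N \setminus \{x,y\}$. If $\{x,y\}$ is a chord of level $j+1$ with midpoint $p$, then $\Delta_\rho(p;x,y)=\eps\lambda^j$. In every other case, $\Delta_\rho(p;x,y)>\eps\lambda^j$.
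\end{proposition}

\begin{proof}
\step{1}{The midpoint} The second term in the definition of $\rho$ makes a non-negative contribution to $\Delta_\rho$, and it contributes nothing when $p$ is the midpoint. In that case the cost is $2\lambda^j-\lambda^{j+1}=\eps\lambda^j$.

\step{2}{Points outside the chord} Suppose that $x=y$, or that $p$ is not on the shorter arc from $x$ to $y$. Then one of $\|p-x\|$ and $\|p-y\|$ is at least $\|x-y\|$, and the other is at least $2^j$. Since $\phi$ is non-decreasing,
\[\Delta_\rho(p;x,y) \ge \phi(2^j/K) \ge \lambda^j/K>\eps\lambda^j.\]

\step{3}{Other points under the chord} In the remaining case, let $i \in \{j,j+1\}$ be the level of the chord. Then $\|p-x\|=tK2^i$ and $\|p-y\|=(1-t)K2^i$ for some $t \in S$. (When $i=j$, we have $t \ne \frac12$ because $K$ is odd.) Lemma~\ref{lem:uneven} gives
\[\Delta_\rho(p;x,y) \ge \lambda^i\big(\phi(t)+\phi(1-t)-1\big)>\eps\lambda^j. \qedhere\]
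\end{proof}

\section{From the circle to the lower bound}
\label{sec:instance}

By Proposition~\ref{prop:chord}, a tour which uses all chords of level $J$ will go on to use all chords of each lower level. We now add $O(M)$ points which force the tour into this starting position. We then take two copies of the result, so that the first point of the run does not matter.

\subsection{Definition of the instance}

List the chords of level $J$ as $\{x_{2i-1},x_{2i}\}$, $1 \le i \le M$. For $1 \le a \le 2M$, let $\bar a$ be the index paired with $a$ in this list. Let $w_0,\dots,w_{2M}$ be the vertices, in cyclic order, of a regular polygon of diameter $U$ in the Euclidean plane.

The space $Y$ consists of the circle, of \emph{gates} $u_1,\dots,u_{2M}$, and of \emph{anchors} $z_0,\dots,z_{2M}$. On the circle we use $\rho$. For $p \in \Z_N$, the other distances between distinct points are
\begin{align*}
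d(u_a,p)&=100U+\rho(x_a,p), & d(u_a,u_b)&=200U+\rho(x_a,x_b),\\
d(z_a,p)&=150U, & d(z_a,z_b)&=250U+|w_a-w_b|,
\end{align*}
and
\[d(u_a,z_b)=\begin{cases}160U & \text{if } b=a,\\ 225U & \text{if } b=\bar a,\\ 249U & \text{otherwise.}\end{cases}\]
Let us check the triangle inequality, calling the gates and anchors \emph{outer} points. It holds for three outer points, since their distances lie in $[160U,251U]$. It holds for one outer point $o$ and two circle points, since on the circle $d(o,\cdot)$ is $1$-Lipschitz and at least $U$. For two outer points $o,o'$ and a circle point $p$, we have $d(o,p) \le 150U \le d(o,o')$. The inequality $d(o,o') \le d(o,p)+d(p,o')$ follows from the triangle inequality for $\rho$ if both are gates, and from $249 \le 250$ or $251 \le 300$ otherwise.

Our instance $X$ is the disjoint union of two copies of $Y \setminus \{z_0\}$. The distance between points $x$ and $y$ of different copies is
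\[1000U+d(x,z_0)+d(z_0,y).\]
This is a metric, because $X$ is a subspace of two copies of $Y$ joined by a segment. A tour can go once around each circle and use at most $8M+2$ further edges, each of length at most $1502U$. Lemma~\ref{lem:phi} and~\eqref{eq:diameter} therefore give
\begin{equation}
\label{eq:opt}
\OPT(X) \le 2\left(\frac{4N}{K}+1\right)+1502(8M+2)U \le \frac{C_0N}{K}
\end{equation}
for a universal constant $C_0$.

\subsection{The order of selection}

Fix a run on $X$. We call the copy which does not contain $p_1$ the \emph{second copy}, and we identify it with $Y \setminus \{z_0\}$.

\begin{lemma}[Reduction to one copy]
\label{lem:one_copy}
The point $p_2$ is an anchor of the second copy. Each later point of that copy maximizes, within the copy, the distance to the points of the copy which have already been selected. The selected points of the first copy are always consecutive in the tour. If they are contracted to the single point $z_0$, then the resulting tours are those of an insertion method in $Y$.
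\end{lemma}

\begin{proof}
Each copy has diameter at most $251U$, and the two copies are more than $1000U$ apart. Hence $p_2$ is a point of the second copy which is farthest from $z_0$, and such a point is an anchor. From then on, the nearest selected point to any point $p$ lies in the same copy as $p$. This proves the first two assertions, and it shows that $c(p) \le 502U$ for every later point $p$.

Inserting $p$ in an edge with both endpoints in the other copy costs at least $2000U-251U$, so this never happens. Thus there are always exactly two edges between the copies. If $p$ and $y$ lie in the second copy and $x$ lies in the first, then $\Delta(p;x,y)$ equals the cost $\Delta(p;z_0,y)$ computed in $Y$. The last two assertions follow.
\end{proof}

\begin{lemma}[Order of selection]
\label{lem:order}
The points of the second copy are selected in the following groups, in this order: the anchors; the gates; the odd multiples of $2^{J-1}$; the multiples of $2^J$; and then, for $j=J-2,\dots,0$ in turn, the odd multiples of $2^j$.
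\end{lemma}

\begin{proof}
Any two anchors are more than $250U$ apart, while every other point is within $249U$ of every anchor. So the anchors come first. After that, each remaining gate is at distance $160U$ from the selected points, and each circle point is at distance at most $150U$. So the gates come next.

The first circle point $p$ to be selected maximizes $\min_a\rho(x_a,p)$. The $x_a$ range over $2^J\Z_N$, so $p$ is an odd multiple of $2^{J-1}$. From then on, the nearest selected point to a circle point is on the circle. As $\rho$ is a strictly increasing function of the cyclic distance and $N$ is a power of two, the run completes the cosets $p+2^i\Z_N$ one after another, in decreasing order of $i$. This is the stated order.
\end{proof}

\subsection{The tour}

\begin{proposition}
\label{prop:long_tour}
Every run on $X$ returns a tour of length at least $N$.
\end{proposition}

\begin{proof}
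By Lemma~\ref{lem:one_copy} we may follow the tours in $Y$, starting from $z_0$, with the points arriving as in Lemma~\ref{lem:order}.

\step{1}{The anchors} A tour of $k \ge 2$ anchors has length $250Uk$ plus the length of the corresponding tour of the points $w_a$. For points in strictly convex position, the convex polygon is the unique shortest tour. The convex polygon on $k+1$ of the points can be obtained from the one on $k$ of them by an insertion, which is therefore the cheapest one. Hence, once all anchors are present, the tour is $z_0,z_1,\dots,z_{2M}$ up to orientation. In particular it contains every edge $z_az_{\bar a}$.

\step{2}{The gates} We claim that each edge $z_az_{\bar a}$ is replaced by the path $z_a,u_a,u_{\bar a},z_{\bar a}$. Suppose that the gates selected before $u_a$ have been placed accordingly. The intended edge for $u_a$ is then $z_az_{\bar a}$ or $z_au_{\bar a}$. The cost of using it is at most
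\[(160+225-250)U=135U \quad\text{or}\quad (160+201-225)U=136U,\]
respectively. The other edge at $z_a$ costs at least $(160+249-251)U=158U$. An edge which does not contain $z_a$ costs at least $(200+200-251)U=149U$. This proves the claim.

\step{3}{Inner edges} Call an edge \emph{inner} if neither of its endpoints is an anchor. Define $\pi(u_a)=x_a$, and $\pi(p)=p$ for $p \in \Z_N$. For an inner edge $xy$ and a circle point $p$, the multiples of $100U$ cancel, so that
\[\Delta(p;x,y)=\Delta_\rho(p;\pi(x),\pi(y)) \le 2U.\]
The other edges have the form $z_az_b$ or $z_au_a$, and inserting $p$ in one of them costs at least $49U$. Circle points are therefore always inserted in inner edges, and it is enough to follow the images of these edges under $\pi$. At the end of Step 2, these images are the chords of level $J$, each occurring once.

\step{4}{The circle} Let $j<J$. Suppose that, just before the odd multiples of $2^j$ arrive, the images of the inner edges are the chords of level $j+1$, each occurring once, together with some trivial pairs. We claim that each odd multiple $p$ of $2^j$ is inserted in the chord of level $j+1$ whose midpoint is $p$. Indeed, if this holds for the earlier points of the group, then that chord is still present. Moreover, every image is a chord of level $j$ or $j+1$ or a trivial pair, and none of them contains $p$. The claim thus follows from Proposition~\ref{prop:chord}. When the group is complete, the chords present are those of level $j$, each occurring once.

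It remains to consider the multiples of $2^J$, which arrive when the chords have level $J-1$. Such a point $p$ equals $x_a$ for some $a$, so it can be inserted at no cost in the inner edge at $u_a$. By Proposition~\ref{prop:chord}, an inner edge whose image does not contain $p$ has positive cost. So $p$ is inserted in an edge whose image contains $p$. This adds a trivial pair and leaves the chords unchanged.

By induction, the final tour has an inner edge for each of the $N$ chords of level $0$. Each of these edges has length at least $\phi(1)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:metric}]
By Proposition~\ref{prop:long_tour} and~\eqref{eq:opt}, every run on $X$ satisfies $|T| \ge (K/C_0)\OPT(X)$. The space has $2N+8M$ points, so $\log|X| \le C_1K\log K$ for a universal constant $C_1 \ge 1$. Given a large $n$, take $K$ to be the largest odd integer not exceeding $\log n/(C_1\log\log n)$.
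\end{proof}

The factor $\log\log n$ arises as follows. The edges of a strand are about $K$ times longer than the current radius, so by~\eqref{eq:basic} halving them can lengthen the strand by a factor of only $1+O(1/K)$. The anchors and gates cost the optimal tour about $K$ times the initial length of a strand. To make up for this, the strands must grow by a factor of $K$. That takes about $K\log K$ levels, and each level doubles the number of points.

\section{Estimates for curves in $\ell^2$}
\label{sec:curves}

For the rest of the paper we work in a finite-dimensional subspace of $\ell^2$, with norm $|\cdot|$. Balls $B(x,r)$ are closed. The letter $C$ denotes a universal constant, which may change from line to line, and a subscript indicates dependence on a parameter. No constant depends on the dimension. For $w \ne 0$ we write $\dir(w)=w/|w|$.

\begin{lemma}[Directions and costs]
\label{lem:elementary}
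If $w \ne 0$, $u$ is a unit vector and $f \ge 0$, then
\begin{equation}
\label{eq:direction}
|\dir(w)-u| \le \frac{2|w-fu|}{|w|}.
\end{equation}
If $p \notin \{x,y\}$, then
\begin{equation}
\label{eq:cost_angle}
\Delta(p;x,y) \le \tfrac12\,|p-x|\cdot|\dir(p-x)-\dir(y-p)|^2.
\end{equation}
\end{lemma}

\begin{proof}
For~\eqref{eq:direction}, note that $\big|w-|w|u\big| \le |w-fu|+\big|f-|w|\big| \le 2|w-fu|$. For~\eqref{eq:cost_angle}, let $u=\dir(y-p)$. Then $|y-x| \ge \ip{y-x}{u}=|y-p|+\ip{p-x}{u}$. Hence $\Delta(p;x,y) \le |p-x|-\ip{p-x}{u}$, which equals the right-hand side of~\eqref{eq:cost_angle}.
\end{proof}

For a set $E$, let $\wid(E)=\inf_L\sup_{x \in E}\dist(x,L)$, where the infimum is over lines. We will use one half of the analyst's traveling salesman theorem. It was proved by Jones \cite{jones} in the plane, by Okikiolu \cite{okikiolu} in each finite dimension, and by Schul \cite{schul} with a constant independent of the dimension. See Badger and McCurdy \cite{bm} for corrections to the proof of the last of these.

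\begin{theorem}[Jones, Okikiolu, Schul]
\label{thm:jones}
Let $A>1$, and let $\Gamma$ be a rectifiable curve in a Hilbert space. Let $(Z_j)_{j \in \Z}$ be an increasing sequence of sets, each $Z_j$ being a maximal $2^{-j}$-separated subset of $\Gamma$. Then
\[\sum_{j \in \Z}\sum_{z \in Z_j}2^j\wid\big(\Gamma \cap B(z,A2^{-j})\big)^2 \le C_A\operatorname{length}(\Gamma).\]
\end{theorem}

Take $\Gamma$ to be the polygon traced by an optimal tour of $X$, and let $X_j$ be as in Section~\ref{sec:phases}. Each $p \in X_j$ is within $2^{-j-2}$ of a point of $Z_{j+2}$, and different points of $X_j$ give different points of $Z_{j+2}$. Theorem~\ref{thm:jones}, with $4A+1$ in place of $A$, therefore yields
\begin{equation}
\label{eq:jones}
\sum_{j \in \Z}\sum_{p \in X_j}2^j\wid\big(X \cap B(p,A2^{-j})\big)^2 \le C_A\,\OPT(X).
\end{equation}

We also need an estimate which counts separately the different passages of a curve through the same place, and which detects backtracking. For a curve $\gamma$ and a compact parameter interval $I$, let $D(I)=\diam\gamma(I)$ and
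\[h(I)=\inf_{x,u,f}\ \sup_{t \in I}|\gamma(t)-x-f(t)u|.\]
Here $x$ is a point, $u$ is a unit vector, and $f:I \to \R$ is \emph{non-decreasing}. The infimum is attained, by Helly's selection theorem, and $h(I) \le h(I')$ when $I \subseteq I'$. The next proposition is a variant of the filtration arguments in \cite{okikiolu,schul}. We give the proof because we need this particular form.

\begin{proposition}[Summing over scales]
\label{prop:square}
Let $\gamma$ be a polygonal curve of length $\ell$, parametrized by arc length on $[0,\ell]$, and let $b>0$. For each $k \in \Z$, let $\CI_k$ be a family of pairwise disjoint compact subintervals of $[0,\ell]$ such that $b2^{-k} \le D(I) \le 4b2^{-k}$ for all $I \in \CI_k$. Assume that there are finitely many intervals in total. Then
\[\sum_k\sum_{I \in \CI_k}\frac{h(I)^2}{D(I)} \le C\ell.\]
\end{proposition}

\begin{proof}
\step{1}{Thinning the families} We treat each residue class of $k$ modulo $10$ separately. We also split each family in two, by taking alternate intervals from left to right. At the price of a factor of $20$, and after reindexing and changing $b$, we may thus assume the following. The families are indexed by $k \ge 0$, and $\delta_k \le D(I) \le 4\delta_k$ for $I \in \CI_k$, where $\delta_k=b2^{-10k}$. Moreover, between any two members of $\CI_k$ there lies an interval $I'$ with $D(I') \ge \delta_k$.

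\step{2}{Nested partitions} Let $W_k$ be the union of all intervals in $\CI_k \cup \CI_{k+1} \cup \cdots$. We show by downward induction that $D(F) \le 5\delta_k$ for every component $F$ of $W_k$. Since $5\delta_{k+1}<\delta_k$, a component of $W_{k+1}$ cannot join two members of $\CI_k$. Hence $F$ is either a component of $W_{k+1}$, or the union of one member of $\CI_k$ and at most two such components. So $D(F) \le 4\delta_k+10\delta_{k+1} \le 5\delta_k$.

The sets $W_k$ decrease with $k$. We can therefore choose successively finer partitions of $[0,\ell]$ into finitely many intervals, called the \emph{cells of level $k$}, so that each component of $W_k$ is a cell of level $k$ and every cell of level $k$ has $D(F) \le 5\delta_k$. Different members of $\CI_k$ lie in different cells of level $k$. It is thus enough to bound the sum of $h(F)^2/\delta_k$ over all $k \ge 0$ and all cells $F$ of level $k$.

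\step{3}{One level and the parallelogram law} Let $\gamma_k$ be the curve which agrees with $\gamma$ at the endpoints of the cells of level $k$ and is affine on each of them. For such a cell $F$, let $x,y$ be the endpoints of $\gamma_k|_F$, let $l$ be the length of $\gamma_{k+1}|_F$, and let $e(F)=l-|x-y|$. These excesses telescope, so their sum over all cells of all levels is at most $\ell$.

Let $z$ be the point at a fraction $\sigma$ of the way along $\gamma_{k+1}|_F$, measured by length, and let $z'=(1-\sigma)x+\sigma y$. By the parallelogram law in its weighted form,
\begin{align*}
|z-z'|^2&=(1-\sigma)|z-x|^2+\sigma|z-y|^2-\sigma(1-\sigma)|x-y|^2\\
&\le \sigma(1-\sigma)\big(l^2-|x-y|^2\big) \le \tfrac14\,e(F)\big(2D(F)+e(F)\big).
\end{align*}
We also have $|z-z'| \le D(F)$, because both points lie in the convex hull of $\gamma(F)$. Using the first bound if $e(F) \le D(F)$ and the second otherwise, we get $|z-z'|^2 \le D(F)e(F)$. So there is a non-decreasing map $g_k$ of $[0,\ell]$, taking each cell $F$ of level $k$ to itself, such that
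\[|\gamma_{k+1}(t)-\gamma_k(g_k(t))| \le \sqrt{5\delta_k\,e(F)} \quad\text{for}\quad t \in F.\]

\step{4}{Conclusion} Fix a cell $F$ of level $k$. For $m \ge k$, let $E_m(F)$ be the sum of $e(F')$ over the cells $F' \subseteq F$ of level $m$. On $F$, the curve $\gamma_k \circ g_k \circ \cdots \circ g_{m-1}$ moves monotonically along a segment. We compare it with $\gamma_m$ using Step 3, and let $m \to \infty$. Since $\gamma_m \to \gamma$ uniformly,
\[h(F) \le \sum_{i \ge 0}\sqrt{5\delta_{k+i}E_{k+i}(F)}=\sqrt{5\delta_k}\,\sum_{i \ge 0}2^{-5i}\sqrt{E_{k+i}(F)}.\]
The Cauchy--Schwarz inequality gives $h(F)^2/\delta_k \le 10\sum_{i \ge 0}2^{-5i}E_{k+i}(F)$. For each fixed $i$, the sum of $E_{k+i}(F)$ over all $k$ and $F$ is at most $\ell$. Summing over $i$ completes the proof.
\end{proof}

\section{Exposed points}
\label{sec:exposed}

Fix a finite set $X \subseteq \ell^2$, a run on $X$ with final tour $T$, and a parameter $\Lambda \ge 10^9$. We will choose $\Lambda$ at the very end, so it matters that the constants denoted by $C$ do not depend on it.

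\subsection{Definition of exposed points}

Let $p$ be a point of phase $j$. Whenever $p$ is understood, we write
\[r=2^{-j}, \qquad s=\Lambda r, \qquad \eta=\wid\big(X \cap B(p,10s)\big),\]
and we add the subscript $p$ when summing over points. Let $L_p$ be a line attaining the infimum in the definition of $\eta$, and let $v$ be a unit vector along it. The \emph{current tour} is the tour into which $p$ is inserted. It contains $X_{j-1}$, and all of its vertices are at distance more than $r$ from $p$. By~\eqref{eq:basic}, $c(p) \le 4r$.

We say that an edge $xy$ of the current tour \emph{covers} $p$ if
\[x,y \in B(p,10s) \quad\text{and}\quad \ip{x-p}{v}\,\ip{y-p}{v} \le 0.\]

\begin{definition}
\label{def:exposed}
The point $p$ is \emph{exposed} if the following conditions hold.
\begin{enumerate}[(i)]
\item\label{it:small} $\diam X>10s$.
\item\label{it:flat} $\eta<r/100$.
\item\label{it:uncovered} No edge of the current tour covers $p$.
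\end{enumerate}
\end{definition}

\begin{lemma}[Points which are not exposed]
\label{lem:not_exposed}
The total cost of the points which are not exposed is at most $C_\Lambda\,\OPT(X)$.
\end{lemma}

\begin{proof}
A non-empty phase has $r<\diam X$. So~\eqref{it:small} fails in at most $1+\log_2(10\Lambda)$ non-empty phases, and each of these costs at most $4\,\OPT(X)$ by~\eqref{eq:one_phase}.

If~\eqref{it:flat} fails, then $c(p) \le 4r \le C\eta^2/r$. If~\eqref{it:uncovered} fails, let $xy$ cover $p$, with $|p-x| \le |p-y|$. Choose the sign of $v$ so that $\ip{p-x}{v}$ and $\ip{y-p}{v}$ are non-negative. The components of $p-x$ and $y-p$ orthogonal to $v$ have norm at most $2\eta$. By~\eqref{eq:direction}, the directions of both vectors are within $4\eta/|p-x|$ of $v$. Then~\eqref{eq:cost_angle} gives
\[c(p) \le \Delta(p;x,y) \le \frac{32\eta^2}{|p-x|} \le \frac{32\eta^2}{r}.\]
Finally, \eqref{eq:jones} with $A=10\Lambda$ shows that
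\begin{equation}
\label{eq:eta_sum}
\sum_{p \ne p_1}\frac{\eta_p^2}{r_p} \le C_\Lambda\,\OPT(X). \qedhere
\end{equation}
\end{proof}

\subsection{The passage next to an exposed point}

Let $\gamma:\R \to \ell^2$ be the periodic arc-length parametrization of the polygon traced by $T$. Each point of $X$ occurs as a vertex once per period, and we call the corresponding parameters its \emph{times}.

Let $p$ be an exposed point of phase $j$. Choose $a=a(p) \in X_{j-1}$ with $|p-a| \le 2r$, and let $\tau \in [0,|T|)$ be a time of $a$. Let
\[I_0(p)=[t^-,t^+]\]
be the largest interval containing $\tau$ on which $\gamma$ stays in $B(a,s)$. By part~\eqref{it:small} of Definition~\ref{def:exposed}, the curve does leave this ball, so $|\gamma(t^\pm)-a|=s$. The \emph{passage} $I(p)$ is the interval from the last time of a point of $X_{j-1}$ strictly before $t^-$ to the first such time strictly after $t^+$. It is contained in $[-|T|,2|T|]$.

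The next lemma is the step which would fail for an arbitrary order of insertion. It relies on the fact that every point of phase $j$ is close to a point which was in the tour before the phase began.

\begin{lemma}[Bounded overlap]
\label{lem:overlap}
For each $j$, every $t \in \R$ lies in $I(p)$ for at most $120$ exposed points $p$ of phase $j$.
\end{lemma}

\begin{proof}
\step{1}{Reduction to a common vertex} Call the times of the points of $X_{j-1}$ \emph{old}. The endpoints of $I(p)$ are old. Its interior contains the old time $\tau$, and all old times in its interior belong to $I_0(p)$. So if $t \in I(p)$, then $I_0(p)$ contains $t$ itself, the last old time before $t$, or the first old time after $t$. It is therefore enough to show, for a given $t_*$, that the set $S$ of exposed points $p$ of phase $j$ with $t_* \in I_0(p)$ has at most $40$ elements.

Let $B_*=B(\gamma(t_*),2s)$. For every $p \in S$, the ball $B_*$ contains both $p$ and $\gamma(I_0(p))$, and it is contained in $B(p,10s)$.

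\step{2}{Three points in a row} Suppose that $|S| \ge 41$, and let $L$ be the line associated with one of the points of $S$. All points of $X \cap B_*$ are within $r/100$ of $L$. The points of $S$ are more than $r$ apart, so their projections to $L$ are at least $r/2$ apart. Hence there are $p',p,p'' \in S$ whose projections occur in this order, with both gaps at least $10r$. Let $a'=a(p')$ and $a''=a(p'')$. Their projections lie on opposite sides of that of $p$, at distance at least $8r$ from it. Thus
\[\ip{a'-p}{a''-p} \le -64r^2+(r/50)^2.\]
The points $a'$, $p$ and $a''$ are also within $r/100$ of $L_p$. So the direction $v$ of that line satisfies
\begin{equation}
\label{eq:opposite}
\ip{a'-p}{v}\,\ip{a''-p}{v} \le -64r^2+2(r/50)^2<0.
\end{equation}

\step{3}{The middle point is covered} The union $I_0(p') \cup I_0(p'')$ is an interval on which $\gamma$ stays in $B_*$, and it contains times of both $a'$ and $a''$. The tour into which $p$ is inserted is a restriction of $T$, and it contains $a'$ and $a''$. It therefore contains a path from $a'$ to $a''$ with all vertices in $B_*$. By~\eqref{eq:opposite}, some edge of this path covers $p$. This contradicts the assumption that $p$ is exposed.
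\end{proof}

The edges near $p$ may be much longer than $s$, so we measure the bending of the passage at all larger scales too. For $i \ge 1$, let $I_i(p)$ be the largest subinterval of $I(p)$ containing $\tau$ on which $\gamma$ stays in $B(a,2^is)$. Let $m \ge 1$ be the least index with $I_m(p)=I(p)$. Define
\[\theta_i(p)=\frac{h(I_i(p))}{2^is} \quad (0 \le i \le m), \qquad \Theta(p)=\sum_{i=0}^m\theta_i(p),\]
and set $\theta_i(p)=0$ for $i>m$.

\begin{lemma}[Total bending]
\label{lem:bending}
We have
\[\sum_{p \text{ exposed}}s_p\,\Theta(p)^2 \le C|T|.\]
\end{lemma}

\begin{proof}
For $i<m$, the interval $I_i(p)$ is not all of $I(p)$, so its image contains a point at distance $2^is$ from $a$. It follows that
\[2^{i-1}s \le D(I_i(p)) \le 2^{i+1}s \quad\text{for}\quad 0 \le i \le m.\]
By Lemma~\ref{lem:overlap}, the passages of any one phase can be divided into $120$ families of pairwise disjoint intervals. (Assign them greedily, in the order of their left endpoints.) Fix $i$. We apply Proposition~\ref{prop:square} $120$ times, to $\gamma$ on $[-|T|,2|T|]$ and to those intervals $I_i(p)$ for which $i \le m$, with $b=2^{i-1}\Lambda$. This gives
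\[\sum_{p \text{ exposed}}2^is_p\,\theta_i(p)^2 \le C|T|.\]
By the Cauchy--Schwarz inequality, $\Theta(p)^2 \le C\sum_i2^{i/2}\theta_i(p)^2$. The sum in the statement is thus at most $C\sum_{i \ge 0}2^{-i/2}|T|$.
\end{proof}

\begin{lemma}[Direction of a passage]
\label{lem:passage}
Let $p$ be exposed, with $\Theta=\Theta(p) \le 10^{-3}$. Then there is a unit vector $u$ with the following properties.
\begin{enumerate}[(i)]
\item\label{it:near} For $\tau \le t \le t^+$, the vector $\gamma(t)-a$ is within $2\Theta s$ of the ray $\{fu : f \ge 0\}$.
\item\label{it:far} For $t \in I(p)$ with $t \ge t^+$,
\[|\gamma(t)-a| \ge s/2 \quad\text{and}\quad |\dir(\gamma(t)-a)-u| \le 28\Theta.\]
\end{enumerate}
The same statements hold for $t^- \le t \le \tau$ and for $t \le t^-$, respectively, with $-u$ in place of $u$.
\end{lemma}

\begin{proof}
\step{1}{One direction for each scale} For $0 \le i \le m$, take a minimizer in the definition of $h(I_i(p))$ and recenter it at $\tau$. This gives a unit vector $u_i$ and a non-decreasing function $f_i$ with $f_i(\tau)=0$ such that
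\begin{equation}
\label{eq:approx}
|\gamma(t)-a-f_i(t)u_i| \le 2\theta_i2^is \quad\text{for}\quad t \in I_i(p).
\end{equation}
Set $u=u_0$. Then~\eqref{it:near} holds, and~\eqref{it:far} holds at $t=t^+$ by~\eqref{eq:direction}.

\step{2}{Comparing the scales} Let $t \in I(p)$ with $t>t^+$, and let $i \ge 1$ be least with $t \in I_i(p)$. For $k<i$, the right endpoint $t_k$ of $I_k(p)$ is less than $t$, so $|\gamma(t_k)-a|=2^ks$. By~\eqref{eq:approx} and~\eqref{eq:direction}, the direction of $\gamma(t_k)-a$ is within $4\theta_k$ of $u_k$ and within $8\theta_{k+1}$ of $u_{k+1}$. Summing over $k$ gives $|u_i-u| \le 12\Theta$.

Since $f_i$ is non-decreasing, $f_i(t) \ge f_i(t_{i-1}) \ge 2^{i-1}s-2\theta_i2^is$. Therefore
\[|\gamma(t)-a| \ge 2^{i-1}s-4\theta_i2^is \ge 2^{i-2}s \ge s/2.\]
One more use of~\eqref{eq:approx} and~\eqref{eq:direction} shows that $\dir(\gamma(t)-a)$ is within $16\theta_i$ of $u_i$. This proves~\eqref{it:far}. The argument for $t \le \tau$ is symmetric.
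\end{proof}

\subsection{The cost of an exposed point}

For each exposed point $p$, fix an edge of the final polygon whose parameter interval contains $t^+$. We say that $p$ has a \emph{long exit} if this edge is longer than $s$, and a \emph{short exit} otherwise. A long exit can pay for $p$ directly. A short exit forces the passage to run along $L_p$, and this will provide a cheap edge for $p$.

\begin{lemma}[Long exits]
\label{lem:long}
The total cost of the exposed points with a long exit is at most $C\Lambda^{-1}|T|$.
\end{lemma}

\begin{proof}
Let $E$ be the parameter interval of the edge chosen for $p$, so that $|E|$ is the length of this edge. The endpoints of $I(p)$ are times of vertices and $t^+$ is in its interior, so $E \subseteq I(p)$. By Lemma~\ref{lem:overlap}, a given $E$ is chosen for at most $120$ points of each phase. It is a long exit only in the phases $j$ with $\Lambda2^{-j}<|E|$. The points for which it is a long exit therefore cost at most
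\[120\sum_{j:\,\Lambda2^{-j}<|E|}4\cdot2^{-j} \le \frac{960\,|E|}{\Lambda}.\]
The possible intervals $E$ have total length at most $3|T|$.
\end{proof}

\begin{proposition}[Short exits]
\label{prop:short}
If $p$ is exposed and has a short exit, then
\[c(p) \le C\,\frac{\eta^2}{r}+C\Lambda^{-1/3}s\,\Theta(p)^2.\]
\end{proposition}

\begin{proof}
\step{1}{Large bending} If $\Theta=\Theta(p)>\Lambda^{-1/3}$, then
\[c(p) \le 4r=4\Lambda^{-1}s \le 4\Lambda^{-1/3}s\,\Theta^2.\]
So we may assume that $\Theta \le \Lambda^{-1/3} \le 10^{-3}$. Let $u$ be given by Lemma~\ref{lem:passage}.

\step{2}{The passage runs along $L_p$} The point $q=\gamma(t^+)$ lies on an edge of length at most $s$. Both endpoints of this edge belong to $X \cap B(p,10s)$, so by convexity $q$ is within $\eta$ of $L_p$. The same is true of $a$. Choose the sign of $v$ so that $\ip{q-a}{v} \ge 0$. Since $|q-a|=s$, \eqref{eq:direction} gives $|\dir(q-a)-v| \le 4\eta/s$. Hence $|u-v| \le 28\Theta+4\eta/s$, and in particular $\ip{u}{v} \ge 0$. Set
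\[\omega=56\Theta+\frac{4\eta}{s} \le \frac1{10}.\]
Lemma~\ref{lem:passage} now gives
\begin{align}
\ip{\gamma(t)-a}{v} &\ge -2\Theta s &&\text{for } \tau \le t \le t^+, \label{eq:no_backtrack}\\
|\dir(\gamma(t)-a)-v| &\le \omega &&\text{for } t \in I(p),\ t \ge t^+, \label{eq:aligned}
\end{align}
and the corresponding bounds on the other side of $\tau$, with $-v$ in place of $v$. The rest of the proof uses only these bounds and Lemma~\ref{lem:passage}. After reversing both time and $v$ if necessary, we may thus assume that $\ip{p-a}{v} \ge 0$.

\step{3}{Choosing an edge} Follow the current tour forwards from $a$. Let $y$ be its first vertex with time greater than $t^+$, and let $x$ be the preceding vertex, which may be $a$. Then $xy$ is an edge of the current tour, and the time of $x$ lies in $[\tau,t^+]$. The time of $y$ lies in $I(p)$, because the endpoints of $I(p)$ are times of points of $X_{j-1}$.

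All vertices from $a$ to $x$ lie in $B(a,s) \subseteq B(p,10s)$, and no edge between them covers $p$. Since $\ip{p-a}{v} \ge 0$, it follows that $\ip{p-x}{v} \ge 0$. On the other hand, \eqref{eq:no_backtrack} gives $\ip{p-x}{v} \le 2r+2\Theta s$. The component of $p-x$ orthogonal to $v$ has norm at most $2\eta \le r$. Therefore
\begin{equation}
\label{eq:near_end}
r<|p-x| \le 3r+2\Theta s \le 5\Lambda^{-1/3}s, \qquad |\dir(p-x)-v| \le \frac{4\eta}{|p-x|}.
\end{equation}

\step{4}{The far endpoint} By Lemma~\ref{lem:passage}, $|y-a| \ge s/2$, whereas $|p-a| \le 2r$. Together with~\eqref{eq:aligned}, this gives $\ip{y-p}{v}>0$ and $|y-p| \ge |y-a|/2$. The component of $y-p$ orthogonal to $v$ has norm at most $\omega|y-a|+2\eta \le 2\omega|y-a|$. So by~\eqref{eq:direction},
\begin{equation}
\label{eq:far_end}
|\dir(y-p)-v| \le 8\omega.
\end{equation}

\step{5}{Conclusion} The algorithm pays no more than the cost of inserting $p$ in $xy$. By~\eqref{eq:cost_angle}, \eqref{eq:near_end} and~\eqref{eq:far_end},
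\begin{align*}
c(p) \le \frac{|p-x|}{2}\left(\frac{4\eta}{|p-x|}+8\omega\right)^2
&\le \frac{16\eta^2}{|p-x|}+64\,|p-x|\,\omega^2\\
&\le \frac{16\eta^2}{r}+C\Lambda^{-1/3}s\left(\Theta^2+\frac{\eta^2}{s^2}\right).
\end{align*}
Since $s \ge r$, this is the required bound.
\end{proof}

\section{The approximation ratio in $\ell^2$}
\label{sec:ratio}

\begin{proof}[Proof of Theorem~\ref{thm:euclid}]
\step{1}{Adding up the costs} By~\eqref{eq:basic}, $|T|$ is the sum of the costs of the points other than $p_1$. By Lemma~\ref{lem:not_exposed}, the points which are not exposed contribute at most $C_\Lambda\,\OPT(X)$. By Lemma~\ref{lem:long}, the exposed points with a long exit contribute at most $C\Lambda^{-1}|T|$. By Proposition~\ref{prop:short}, \eqref{eq:eta_sum} and Lemma~\ref{lem:bending}, those with a short exit contribute at most
\[C\sum_{p \ne p_1}\frac{\eta_p^2}{r_p}+C\Lambda^{-1/3}\sum_{p \text{ exposed}}s_p\,\Theta(p)^2 \le C_\Lambda\,\OPT(X)+C\Lambda^{-1/3}|T|.\]

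\step{2}{Choice of $\Lambda$} We have shown that there is a universal constant $C_2$ such that, for every $\Lambda \ge 10^9$,
\[|T| \le C_\Lambda\,\OPT(X)+C_2\Lambda^{-1/3}|T|.\]
Take $\Lambda=\max(10^9,(2C_2)^3)$. The last term is then at most $|T|/2$, so $|T| \le 2C_\Lambda\,\OPT(X)$. This constant does not depend on $X$, on its dimension or on the run.
\end{proof}

\begin{thebibliography}{99}

\bibitem{aa}
N.~Alon and Y.~Azar.
On-line Steiner trees in the Euclidean plane.
\emph{Discrete Comput. Geom.}, 10:113--121, 1993.

\bibitem{azar}
Y.~Azar.
Lower bounds for insertion methods for TSP.
\emph{Combin. Probab. Comput.}, 3:285--292, 1994.

\bibitem{bm}
M.~Badger and S.~McCurdy.
Subsets of rectifiable curves in Banach spaces, I and II.
\emph{Illinois J. Math.}, 67, 2023.

\bibitem{bkp}
V.~Bafna, B.~Kalyanasundaram, and K.~Pruhs.
Not all insertion methods yield constant approximate tours in the Euclidean plane.
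\emph{Theoret. Comput. Sci.}, 125:345--353, 1994.

\bibitem{bgn}
Y.~Bartal, L.-A. Gottlieb, and O.~Neiman.
On the impossibility of dimension reduction for doubling subsets of $\ell_p$.
\emph{SIAM J. Discrete Math.}, 29:1207--1222, 2015.

\bibitem{bentley}
J.~L. Bentley.
Fast algorithms for geometric traveling salesman problems.
\emph{ORSA J. Comput.}, 4:387--411, 1992.

\bibitem{hurkens}
C.~A.~J. Hurkens.
Nasty TSP instances for farthest insertion.
In \emph{Proceedings of the 2nd Conference on Integer Programming and Combinatorial Optimization}, pages 346--352, 1992.

\bibitem{iw}
M.~Imase and B.~M. Waxman.
Dynamic Steiner tree problem.
\emph{SIAM J. Discrete Math.}, 4:369--384, 1991.

\bibitem{jones}
P.~W. Jones.
Rectifiable sets and the traveling salesman problem.
\emph{Invent. Math.}, 102:1--15, 1990.

\bibitem{laakso}
T.~J. Laakso.
Plane with $A_\infty$-weighted metric not bilipschitz embeddable to $\R^n$.
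\emph{Bull. London Math. Soc.}, 34:667--676, 2002.

\bibitem{mry}
J.~Miller, J.~Ransford, and F.~Yip.
On the $\ell^2$ distortion of random triangulations.
arXiv:2609.40138, 2026.

\bibitem{okikiolu}
K.~Okikiolu.
Characterization of subsets of rectifiable curves in $\R^n$.
\emph{J. London Math. Soc. (2)}, 46:336--348, 1992.

\bibitem{rsl}
D.~J. Rosenkrantz, R.~E. Stearns, and P.~M. Lewis~II.
An analysis of several heuristics for the traveling salesman problem.
\emph{SIAM J. Comput.}, 6:563--581, 1977.

\bibitem{schul}
R.~Schul.
Subsets of rectifiable curves in Hilbert space---the analyst's TSP.
\emph{J. Anal. Math.}, 103:331--375, 2007.

\end{thebibliography}

\end{document}
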